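\documentclass[12pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dfdt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\Tgel}{T_{\mathrm{gel}}}
\newcommand{\tc}{\tilde c}
\newcommand{\tv}{\tilde v}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\title{Self-organized criticality in Smoluchowski's equation\\ with a product kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
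\maketitle

\begin{abstract}
We study Smoluchowski's coagulation equation with the kernel $(mm')^a$, $1/2<a<1$, and more generally with product kernels of this order of growth. These kernels produce a gel in finite time but, unlike the multiplicative kernel, they are not explicitly solvable. It was predicted in the early 1980s that the system stays critical once the gel has appeared, the concentration of clusters of size $m$ decaying like $m^{-a-3/2}$. We prove this prediction, at almost every time, for every solution with finite initial mass. Precisely, the mass in solution is absolutely continuous, the rate $J_t$ at which it is lost is positive for almost every $t$ after gelation and, barring periodicity,
\[
c_t(m)\sim\sqrt{J_t/2\pi}\;m^{-a-3/2},\qquad m\to\infty,
\]
for almost every such $t$. The main tool is a new monotonicity formula for a R\'enyi-type entropy of order $1/3$, whose equality cases are the predicted power laws.
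\end{abstract}

\noindent\textbf{Keywords}: gelation, Kolmogorov--Zakharov spectrum, monotonicity formula, self-organized criticality, Smoluchowski's coagulation equation

\medskip
\noindent\textbf{MSC 2020}: Primary: 82C05; Secondary: 34A35, 60K35, 82C27

\section{Introduction}

\subsection{Motivation}

Consider clusters which merge in pairs in a well-mixed medium, two clusters of sizes $m$ and $m'$ doing so at rate $K(m,m')$. The concentrations $c_t(m)$, $m\ge1$, obey Smoluchowski's equation
\begin{equation}\label{eq:smolu}
\dfdt c_t(m)=\frac12\sum_{m'=1}^{m-1}K(m',m-m')c_t(m')c_t(m-m')-\sum_{m'\ge1}K(m,m')c_t(m)c_t(m'),
\end{equation}
see \cite{AldousDSM} for a survey. When $K$ grows fast enough, the \emph{mass in solution}
\[
n_t=\sum_{m\ge1}m\,c_t(m)
\]
starts to decrease at a finite time $\Tgel$. The missing mass has escaped to infinite size, and forms the \emph{gel}.

For the multiplicative kernel $K(m,m')=mm'$, what happens next can be computed. Starting from monomers, one has $\Tgel=1$ and, for all $t\ge1$,
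\begin{equation}\label{eq:mult}
n_t=\frac1t,\qquad c_t(m)=\frac{m^{m-2}e^{-m}}{t\,m!}\sim\frac1{t\sqrt{2\pi}}\,m^{-5/2},
\end{equation}
see \cite{Kokholm,LT81}. Thus the power law that the Erd\H{o}s--R\'enyi graph displays only at its critical point persists at all later times. This is an instance of \emph{self-organized criticality} (SOC). R\'ath \cite{Rath} extended it to polydisperse initial conditions. Merle and Normand \cite{MN} explained it microscopically: in their discrete model, the particles in solution form an essentially critical random graph at any time after gelation.

These results rest on the exact solvability of the multiplicative kernel, whereas the phenomenon is expected to come with gelation itself. The basic test case is
\[
K(m,m')=(mm')^a,\qquad \tfrac12<a<1,
\]
where a cluster of size $m$ reacts only through a surface of area $m^a$. A tail $c(m)=h\,m^{-a-3/2}$ carries the same flux of mass $2\pi h^2$ across all large sizes. This led Leyvraz and Tschudi \cite{LT82} and Hendriks, Ernst and Ziff \cite{HEZ} to predict that after gelation the gel grows at a positive rate $J_t$, and that
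\begin{equation}\label{eq:KZ}
c_t(m)\sim\sqrt{\frac{J_t}{2\pi}}\;m^{-a-3/2}.
\end{equation}
In the language of turbulence, \eqref{eq:KZ} is the Kolmogorov--Zakharov spectrum of the mass cascade \cite{CRZ}.

The flux argument identifies the exponent, but it only involves time averages of a quadratic quantity. It does not prevent the growth of the gel from pausing, or from occurring in bursts on a null set of times. Neither does it prevent the tail from oscillating, faster and faster as the size increases. Our goal is to rule out these three scenarios.

\subsection{Definition of the model}

We fix $a\in(1/2,1)$ and consider a \emph{product kernel} $K(m,m')=r(m)r(m')$. The \emph{reactivity} $r:(0,\infty)\to(0,\infty)$ is assumed to satisfy, for some $\Lambda\ge1$ and all $x,y>0$,
\begin{equation}\label{eq:r}
\Lambda^{-1}x^a\le r(x)\le\Lambda x^a,\qquad |\log r(x)-\log r(y)|\le\Lambda|\log x-\log y|.
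\end{equation}
The main example is $r(x)=x^a$. With $v_t(m)=r(m)c_t(m)$, equation \eqref{eq:smolu} reads
\begin{equation}\label{eq:Q}
\dfdt c_t(m)=Q_m(v_t),\qquad Q_m(v)=\frac12\sum_{i+j=m}v(i)v(j)-v(m)\sum_{j\ge1}v(j).
\end{equation}

\begin{defn}
A \emph{solution} is a family of nonnegative continuous functions $t\mapsto c_t(m)$ on $\R^+$ such that $0<n_0<\infty$, the function $\sum_m v_t(m)$ is locally integrable, and the integrated form of \eqref{eq:Q} holds.
\end{defn}

Solutions exist for all such initial conditions \cite{LT81,Norris}. Our results hold for every solution, so uniqueness plays no role.

By \eqref{eq:Q}, each partial sum $\sum_{m\le k}m\,c_t(m)$ is continuous and nonincreasing. Hence $(n_t)$ is nonincreasing and right-continuous. We use the following notation.
\begin{itemize}
\item $\Tgel=\inf\{t:n_t<n_0\}$. It is known to be finite \cite{Jeon,EMP}, which also follows from Lemma~\ref{lem:upper}.
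\item $\mu$ is the \emph{gel measure} on $(0,\infty)$, defined by $\mu(s,t]=n_s-n_t$.
\item $J_t=-\mathrm{d}n_t/\mathrm{d}t$, which exists for almost every $t$, is the density of the absolutely continuous part of $\mu$.
\item $\s=a-1/2\in(0,1/2)$.
\item $C$ and $\kappa$ are positive constants, respectively large and small, which may change from line to line. Unless stated otherwise, they depend only on $a$ and $\Lambda$.
\end{itemize}

\subsection{Results}

Our first result says that the gel grows without bursts and without pauses.

\begin{theorem}\label{th:gel}
Assume \eqref{eq:r}. For any solution, $(n_t)$ is absolutely continuous on $\R^+$, and $J_t>0$ for almost every $t>\Tgel$.
\end{theorem}

The second one is our main result.

\begin{theorem}\label{th:main}
Assume \eqref{eq:r}, and consider a solution such that the sizes present at time $0$ have greatest common divisor $1$. Then, for almost every $t>\Tgel$,
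\begin{equation}\label{eq:main}
\lim_{m\to\infty}m^{3/2}\,r(m)\,c_t(m)=\sqrt{\frac{J_t}{2\pi}}\in(0,\infty).
\end{equation}
In particular, for $K(m,m')=(mm')^a$ and almost every $t>\Tgel$, \eqref{eq:KZ} holds and
\[
\sum_{m\ge k}m\,c_t(m)\sim\frac1{a-1/2}\sqrt{\frac{J_t}{2\pi}}\;k^{1/2-a},\qquad k\to\infty.
\]
\end{theorem}

The arithmetic condition is necessary, and can always be achieved by changing the unit of size. No assumption is made on the initial tail beyond finite mass. For instance, the theorem applies to monodisperse initial conditions, in which case the power law is entirely created by the dynamics.

Setting formally $a=1$ and $J_t=1/t^2$ gives back \eqref{eq:mult}. Moreover, \eqref{eq:main} shows that a cluster sampled proportionally to its reactivity has size $m$ with probability of order $m^{-3/2}$, whatever the function $r$. This is the exponent of the total progeny of a critical Galton--Watson tree. The exponent explained by the random graphs of \cite{MN} is thus universal among these kernels, although no such graph is available here.

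\subsection{Organization of the paper}

The proof consists of the following steps.
\begin{itemize}
\item In Section \ref{sec:flux}, we show that a large mass at large sizes gels quickly (Lemma~\ref{lem:upper}), and that mass cannot cross a size without leaving clusters behind (Lemma~\ref{lem:wake}). It follows that $(n_t)$ is continuous, and strictly decreasing after $\Tgel$.
\item Section \ref{sec:mono} contains the monotonicity formula (Proposition~\ref{prop:mono}). It is an inequality for $Q$ alone, valid for arbitrary sequences.
\item In Section \ref{sec:gel}, we apply it to a coarse-grained version of the solution. This gives a reverse H\"older inequality for $\mu$ (Proposition~\ref{prop:RH}), whence Theorem~\ref{th:gel}.
\item In Section \ref{sec:conv}, we zoom in on large sizes around a typical time. We prove tightness, and identify the limit through the equality case of the formula. This yields Theorem~\ref{th:main}.
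\end{itemize}
Section \ref{sec:conclusion} discusses particle systems and some questions left open.

\subsection{Related works}

\subsubsection{SOC for the multiplicative kernel}

For $K(m,m')=mm'$ and general initial conditions, the solution after gelation was obtained by Normand and Zambotti \cite{NZ} and by R\'ath \cite{Rath}, through a Burgers equation for the generating function. Fournier and Lauren\c cot \cite{FL} derived \eqref{eq:smolu} from a particle system in which large clusters are inert. The system studied in \cite{MN} is of this type, and is a mean-field version of Aldous' frozen percolation \cite{AldousFP}. See \cite{RT} for forest fires, and \cite{RSY} for recent results on fluctuations. The tail estimate in Theorem~\ref{th:main} is the analogue of the property by which SOC is characterized in \cite{Rath,RT}. For $a<1$, the Burgers equation becomes nonlocal and the method of characteristics no longer solves it.

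\subsubsection{Known results for other kernels}

Gelation has been established for large classes of kernels, see \cite{Jeon,EMP,Fournier}. Much less is known about the tail afterwards, and the closest results are the following.
\begin{itemize}
\item Leyvraz \cite{Leyvraz} constructed, for $(mm')^a$, special solutions of the form $b(m)/(t+t_0)$, which lose mass from the start.
\item Escobedo, Mischler and Perthame \cite{EMP} proved bounds, integrated in time and size, which single out the exponent in \eqref{eq:KZ}. Their lower bounds concern time intervals on which mass is known to be lost.
\item Escobedo and Vel\'azquez \cite{EV} constructed, for a short time, solutions of the continuous equation with the tail \eqref{eq:KZ}, starting from smooth data which already have this tail.
\end{itemize}
To our knowledge, \eqref{eq:KZ} had not been derived from general initial conditions, or from monodisperse ones, for any $a\in(1/2,1)$.

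\subsubsection{Origin of the tools}

The first step of Lemma~\ref{lem:upper} is the usual gelation estimate of \cite{Jeon,EMP}. Proposition~\ref{prop:mono} was suggested by the transport proofs of Young's inequality by Barthe \cite{Barthe} and of the entropy power inequality by Rioul \cite{Rioul}. The rotation of two Gaussian variables used there is replaced by the doubling of their angle, which appears in an identity of Shepp \cite{Shepp}. The use of a reverse H\"older inequality in Section~\ref{sec:gel} follows the theory of $A_\infty$ weights \cite{CF}, and Lemma~\ref{lem:tight} adapts the doubling of variables of Ishii and Lions \cite{IL}. The proofs below do not rely on any result from these papers.

\section{Flux of mass}\label{sec:flux}

\subsection{Transforms and scaling}

In order to rescale freely, we allow sizes to take their values in any lattice $\delta\N$, until the end of Section~\ref{sec:gel}. No constant will depend on $\delta$.

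Since $a<1$ and the mass is bounded, $t\mapsto v_t$ is continuous in $\ell^1$. Therefore, for any bounded $f$,
\begin{equation}\label{eq:weak}
\dfdt\sum_xf(x)c_t(x)=\frac12\sum_{x,y}v_t(x)v_t(y)\big(f(x+y)-f(x)-f(y)\big).
\end{equation}
For $q>0$, define
\[
M_t(q)=\sum_xx\,c_t(x)(1-e^{-qx}),\qquad \psi_t(q)=\sum_xv_t(x)(1-e^{-qx}),\qquad J_t(q)=\frac{\psi_t(q)^2}{2q}.
\]
One may think of $M_t(q)$ as the mass in solution above size $1/q$, and of $J_t(q)$ as the flux across that size. Both $M_t$ and $\psi_t$ are increasing and concave. We write $\psi_t'$ for the derivative in $q$, so that $q\psi_t'(q)\le\psi_t(q)$. We will often use that $z\wedge1\le2(1-e^{-z})$.

Taking $f(x)=xe^{-qx}$ in \eqref{eq:weak} gives
\begin{equation}\label{eq:flux}
\int_s^t\psi_u(q)\psi_u'(q)\dd u=\mu(s,t]+M_t(q)-M_s(q).
\end{equation}
Averaging this over $(0,q)$, we obtain
\begin{equation}\label{eq:J}
\int_s^tJ_u(q)\dd u\le\mu(s,t]+M_t(q)\le n_0,\qquad \lim_{q\to0}\int_s^tJ_u(q)\dd u=\mu(s,t].
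\end{equation}
We also have
\begin{equation}\label{eq:compare}
M_t(q)\le C\int_0^q\psi_t(p)\,p^{a-2}\dd p,\qquad \psi_t(q)\le Cq\int_q^\infty M_t(p)\,p^{-1-a}\dd p.
\end{equation}
These hold term by term, since
\[
\int_0^q(1-e^{-px})p^{a-2}\dd p\ge\kappa x^{1-a}\big((qx)^a\wedge1\big),\qquad \int_q^\infty(1-e^{-px})p^{-1-a}\dd p\ge\kappa(x^a\wedge q^{-a}).
\]

Finally, for $\lambda,\tau>0$ and $t_0\ge0$, the family $\hat c_t(x)=\tau\lambda^{2a}c_{t_0+\tau t}(\lambda x)$ is a solution for the reactivity $\lambda^{-a}r(\lambda x)$, which satisfies \eqref{eq:r} with the same $\Lambda$. At corresponding times,
\begin{equation}\label{eq:scaling}
\hat n=\tau\lambda^{2\s}n,\qquad \hat M(q)=\tau\lambda^{2\s}M(q/\lambda),\qquad \hat\psi(q)=\tau\lambda^a\psi(q/\lambda).
\end{equation}
As $\s>0$, the units of time and mass can be chosen independently. This is what we mean by \emph{rescaling}.

\subsection{Two estimates}

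\begin{lemma}\label{lem:upper}
Let $0\le s<t$, $q>0$ and $\eps=q^{2\s}/(t-s)$. Then
\[
M_s(q)\le\mu(s,t]+C\sqrt{\eps\,\mu(s,t]}+C\eps,\qquad \psi_s(q)\le Cq^{1-a}\big(\mu(s,t]+\eps\big).
\]
\end{lemma}

\begin{proof}
Write $b=\mu(s,t]$ and $F(u)=\int_s^uM_w(q)^2\dd w$. By \eqref{eq:compare}, Minkowski's inequality and \eqref{eq:J}, for $u\le t$,
\[
F(u)\le C\left(\int_0^qp^{a-3/2}\sqrt{b+M_u(p)}\dd p\right)^2\le C_1q^{2\s}\big(b+M_u(q)\big).
\]
We may assume that $d=M_s(q)-b$ is positive. Then $M_u(q)\ge d$ on $[s,t]$ by \eqref{eq:flux}, so that $F(u_0)\ge d^2(t-s)/2$ at $u_0=(s+t)/2$.

If $F(u_0)\le2C_1q^{2\s}b$, we get $d^2\le4C_1\eps b$. Otherwise, $F(u)\le2C_1q^{2\s}M_u(q)$ on $[u_0,t]$, that is, $F'\ge F^2/(2C_1q^{2\s})^2$ almost everywhere. Integrating gives $1/F(u_0)\ge(t-s)/(8C_1^2q^{4\s})$, whence $d\le4C_1\eps$. This proves the first bound. The second follows from it and \eqref{eq:compare}, the integral being convergent since $2\s<a$.
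\end{proof}

The next lemma bounds the mass which has crossed the size $1/q$ by the mass still found around that size.

\begin{lemma}\label{lem:wake}
Let $0\le s<t$, $q>0$ and $E=q^{-a}\int_s^t\psi_u(q)\dd u$. Then
\[
\mu(s,t]-M_s(q)\le CE\exp\big(CE^{1/(1-a)}\big)\,q^a\psi_t'(q/2).
\]
\end{lemma}

\begin{proof}
Let $Y_u(p)=\sum_xx^{1+a}c_u(x)e^{-px}$, which is within a factor $\Lambda$ of $\psi_u'(p)$. By \eqref{eq:weak} and symmetry, for $p\le q$,
\begin{align*}
\partial_uY_u(p)&=\sum_{x,y}xv_u(x)v_u(y)\big((x+y)^ae^{-p(x+y)}-x^ae^{-px}\big)\\
&\ge-\psi_u(q)\sum_xr(x)x^{1+a}c_u(x)e^{-px}.
\end{align*}
By Young's inequality, $r(x)\le q^{-a}\big(qx/(2E)+CE^{a/(1-a)}\big)$. Fix $u_0\in[s,t]$, and for $u\in[u_0,t]$ let
\[
p(u)=q-\frac{q^{1-a}}{2E}\int_{u_0}^u\psi_w(q)\dd w\in[q/2,q].
\]
The variation of $p(u)$ compensates the term $qx/(2E)$, so that
\[
\frac{\mathrm{d}}{\mathrm{d}u}Y_u(p(u))\ge-CE^{a/(1-a)}q^{-a}\psi_u(q)\,Y_u(p(u)).
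\]
Hence $\psi'_{u_0}(q)\le\Lambda^2\exp(CE^{1/(1-a)})\psi_t'(q/2)$ for all $u_0\in[s,t]$. It remains to insert this in \eqref{eq:flux}.
\end{proof}

\subsection{Consequences on the gel}

\begin{prop}\label{prop:holder}
There is $\beta\in(0,1]$, depending only on $a$ and $\Lambda$, such that for $0<\tau\le t$ and $0<h\le1$,
\[
\mu(t-h\tau,t+h\tau]\le2h^\beta\mu(t-\tau,t+\tau].
\]
In particular, $(n_t)$ is continuous.
\end{prop}

\begin{proof}
By iteration, it suffices to find $h\in(0,1/2)$ for which the left-hand side is always at most $\frac12\mu(t-\tau,t+\tau]$. After rescaling, $t=\tau=1$ and $\mu(0,2]=1$. Assume that $\mu(1-h,1+h]>1/2$. By Lemma~\ref{lem:upper},
\[
M_u(1)\le C,\qquad \psi_u(q)\le Cq^{1-a}\qquad(u\le3/2,\ q\le1).
\]
Let $L$ be a large constant. Consider $q\in\{1,\frac12,\frac14,\dots\}$ such that $h\le Lq^{2\s}\le1/2$, and set $s=1-h-Lq^{2\s}\ge0$. If $L$ is large enough, Lemma~\ref{lem:upper} gives $M_s(q)\le\mu(s,1-h]+1/4$, so that $\mu(s,1+h]-M_s(q)\ge1/4$. We apply Lemma~\ref{lem:wake} on $[s,1+h]$, where $E\le CL$, and get $q^a\psi'_{1+h}(q/2)\ge\kappa$.

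On the other hand, summing over all dyadic $q\le1$,
\[
\sum_qq^a\psi'_{1+h}(q/2)\le C\sum_xx(x^a\wedge1)c_{1+h}(x)\le C\big(M_{1+h}(1)+\psi_{1+h}(1)\big)\le C.
\]
The number of admissible values of $q$ is thus bounded, and $h$ is bounded below by a positive constant. Any smaller $h$ has the required property.
\end{proof}

\begin{prop}\label{prop:nogap}
The function $(n_t)$ is strictly decreasing on $[\Tgel,\infty)$.
\end{prop}

\begin{proof}
If not, there are $0<t<t'$ such that $\mu(t,t']=0$, while $\mu(u,t]>0$ for all $u<t$. By Lemma~\ref{lem:upper}, there is $B<\infty$ with $M_t(q)\le Bq^{2\s}$ and $\psi_t(q)\le Bq^a$ for all $q$.

For small $\tau>0$, let $u$ maximize $e^{u/\tau}\mu(u,t]$ on $[0,t]$. Then $u<t$, and $u\to t$ as $\tau\to0$. Rescale so that the times $u-\tau$ and $u$ become $0$ and $1$, and $\mu(u,t]$ becomes $1$. Call $T$ the image of $t$, and let $\eps=B\tau$. By \eqref{eq:scaling}, the rescaled solution satisfies
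\[
\mu(1,T]=1,\qquad \mu(s,T]\le e^{1-s}\ \ (0\le s\le T),\qquad M_T(q)\le\eps q^{2\s},\qquad \psi_T(q)\le\eps q^a.
\]
Moreover, $\eps T=B(t-u+\tau)\le1$ for small $\tau$.

For $q\le1$, \eqref{eq:J} gives $\int_s^T\psi_w(q)^2\dd w\le2(e^{1-s}+\eps)$. Using the Cauchy--Schwarz inequality on each interval $[2^k-1,2^{k+1}-1]\cap[0,T]$, we deduce that
\[
\int_0^T\psi_w(q)\dd w\le C+C\sqrt{\eps T}\le C.
\]
Since $\mu(0,1]\le e$, Lemma~\ref{lem:upper} provides a constant $q_0\le1$ such that $M_0(q_0)\le\mu(0,1]+1/2$. Hence $\mu(0,T]-M_0(q_0)\ge1/2$, and Lemma~\ref{lem:wake} yields $\psi_T'(q_0/2)\ge\kappa$. But $\psi_T'(q_0/2)\le C\eps$, a contradiction when $\tau$ is small.
\end{proof}

\section{Monotonicity formula}\label{sec:mono}

\subsection{A warming-up computation}

This paragraph only serves as motivation. Consider
\[
\cL_t=\sum_m\frac{v_t(m)^{1/3}}{r(m)},\qquad\text{so that, formally,}\qquad \dfdt\cL_t=\frac13\sum_mv_t(m)^{-2/3}Q_m(v_t).
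\]
The reactivity has disappeared from the right-hand side. We want to show that this sum is nonnegative, up to a loss at infinity, by a chain of inequalities which are all sharp for $v_m=hm^{-3/2}$ at large sizes.

For this sequence, $v_{i+j}=v_i\,(i/(i+j))^{3/2}$. The idea is to express the ratio through the tails $V_k=\sum_{m\ge k}v_m$ instead of the sizes. Since $V_k\sim2hk^{-1/2}$,
\[
\frac i{i+j}\approx\frac{V_j^2}{V_i^2+V_j^2}.
\]
With this choice and the exponent $1/3$, the sums that appear telescope for \emph{every} sequence $v$.

\subsection{Result}

Let $(v_k)_{k\ge1}$ be a nonnegative summable sequence with infinite support. Let $V_k=\sum_{m\ge k}v_m$ and $R=V_1$. Define
\[
\xi(x,y)=\frac{y^2}{x^2+y^2},\qquad H(z)=z-3z^{1/3}+2=(z^{1/3}-1)^2(z^{1/3}+2).
\]
Note that $H$ is convex and that $H(z)\ge2(z^{1/3}-1)^2$. Given a second sequence $(g_k)$, and writing $\xi$ for $\xi(V_i,y)$, we set
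\[
\Theta_{ij}=\int_{V_{j+1}}^{V_j}\xi(3-2\xi)\dd y,\qquad
D_{ij}=g_{i+j}^{1/3}\int_{V_{j+1}}^{V_j}\xi^{1/2}(3-2\xi)\,H\Big(\frac{\xi^{3/2}v_i}{g_{i+j}}\Big)\dd y,
\]
the latter whenever $g_{i+j}>0$. The term $D_{ij}\ge0$ is the \emph{dissipation}. The most important case is $g=v$.

\begin{prop}\label{prop:mono}
Let $(\chi_k)$ be nonnegative with finite support, and assume that $g_k>0$ on this support. Then
\[
\sum_k\chi_kg_k^{-2/3}Q_k(v)\ge3\sum_{i,j}(\chi_{i+j}-\chi_i)v_i^{1/3}\Theta_{ij}+\sum_{i,j}\chi_{i+j}D_{ij}-2R\sum_k\chi_kg_k^{1/3}H\Big(\frac{v_k}{g_k}\Big).
\]
\end{prop}

\begin{proof}
Let $P(\xi)=\xi^2(3-2\xi)$ and $W(x,y)=(y^2-x^2)/\sqrt{x^2+y^2}$. Direct computations show that $P$ is increasing on $[0,1]$ and that
\begin{equation}\label{eq:algebra}
P(\xi)+P(1-\xi)=1,\qquad \partial_yW=\xi^{1/2}(3-2\xi),\qquad \partial_y(y\xi)=\xi(3-2\xi).
\end{equation}
Set
\[
A_{ij}=W(V_i,V_j)-W(V_i,V_{j+1}),\qquad B_{ij}=v_i\int_{V_{j+1}}^{V_j}P(\xi(V_i,y))\dd y.
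\]
Expanding $H$ in the definition of $D_{ij}$, we find, for $k=i+j$,
\begin{equation}\label{eq:expand}
D_{ij}=g_k^{-2/3}B_{ij}-3v_i^{1/3}\Theta_{ij}+2g_k^{1/3}A_{ij}.
\end{equation}
We sum the three terms in turn.

\begin{enumerate}
\item Since $\xi$ is decreasing in $x$, the number $B_{ij}$ is at most the integral of $P(\xi(x,y))$ over $[V_{i+1},V_i]\times[V_{j+1},V_j]$. As $\xi(y,x)=1-\xi(x,y)$, the first identity in \eqref{eq:algebra} gives $B_{ij}+B_{ji}\le v_iv_j$. Thus
\[
\sum_{i+j=k}B_{ij}\le Q_k(v)+Rv_k.
\]
\item By the last identity in \eqref{eq:algebra}, $\sum_j\Theta_{ij}=R\xi_i$, where $\xi_i=\xi(V_i,R)$.
\item Since $W$ is antisymmetric, $A_{ij}+A_{ji}=W(V_{i+1},V_j)-W(V_i,V_{j+1})$. This telescopes along $i+j=k$, whence
\[
\sum_{i+j=k}A_{ij}=W(V_k,R)=R\,\frac{2\xi_k-1}{\sqrt{\xi_k}}.
\]
\end{enumerate}
Multiply \eqref{eq:expand} by $\chi_{i+j}$ and sum over $i,j$. Writing $z_k=(v_k/g_k)^{1/3}$, we get
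\begin{multline*}
\sum_k\chi_kg_k^{-2/3}Q_k(v)\ge3\sum_{i,j}(\chi_{i+j}-\chi_i)v_i^{1/3}\Theta_{ij}+\sum_{i,j}\chi_{i+j}D_{ij}\\
+R\sum_k\chi_kg_k^{1/3}\Big(3\xi_kz_k-2\,\frac{2\xi_k-1}{\sqrt{\xi_k}}-z_k^3\Big).
\end{multline*}
Now, for $\xi\in(0,1]$,
\[
3\xi-1-2\,\frac{2\xi-1}{\sqrt\xi}=\frac{(1-\sqrt\xi)^2(3\sqrt\xi+2)}{\sqrt\xi}\ge\frac54(1-\xi)^2.
\]
Dropping the index $k$, the last bracket is therefore at least
\[
-H(z^3)-3(1-\xi)(z-1)+\frac54(1-\xi)^2\ge-H(z^3)-\frac95(z-1)^2\ge-2H(z^3).\qedhere
\]
\end{proof}

We record that
\begin{equation}\label{eq:Theta}
\Theta_{ij}\le2v_j\quad\text{for all }i,j,\qquad\qquad \Theta_{ij}\ge v_j/10\quad\text{for }j\le i.
\end{equation}
For the lower bound, note that on the upper half of $[V_{j+1},V_j]$ we have $y\ge V_j/2\ge V_i/2$, so that $\xi\ge1/5$.

\subsection{Loss at infinity}

To use weights with infinite support, we introduce $\theta_N(m)=(1-m/N)_+$, where $N$ is a power of $2$, and
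\[
\cF_N(v)=\sum_{i,j}\big(\theta_N(i)-\theta_N(i+j)\big)v_i^{1/3}\Theta_{ij}.
\]
If $\chi$ is nondecreasing with values in $[0,1]$, Proposition~\ref{prop:mono} applied to $\theta_N\chi$ gives
\begin{equation}\label{eq:cut}
\begin{split}
\frac13\sum_k\theta_N(k)\chi_kg_k^{-2/3}Q_k(v)\ge{}&\sum_{i,j}\theta_N(i)(\chi_{i+j}-\chi_i)v_i^{1/3}\Theta_{ij}+\frac13\sum_{i,j}\theta_N(i+j)\chi_{i+j}D_{ij}\\
&-\cF_N(v)-R\sum_k\theta_N(k)\chi_kg_k^{1/3}H(v_k/g_k).
\end{split}
\end{equation}
The important point is that the loss $\cF_N$ does not see the singular part of $\mu$.

\begin{lemma}\label{lem:loss}
Consider a solution, and a measurable family $(\tv_u)$ of sequences as above such that $\sum_m\tv_u(m)(1-e^{-qm})\le\psi_u(q)$ for all $u$ and $q$. Then, for $s<t$,
\[
\limsup_{N\to\infty}\int_s^t\cF_N(\tv_u)\dd u\le C\int_s^tJ_u^{2/3}\dd u.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Theta}, $\cF_N(\tv_u)\le C\psi_u(1/N)\sum_{i<N}\tv_u(i)^{1/3}$. By H\"older's inequality,
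\[
\sum_{2^l\le i<2^{l+1}}\tv_u(i)^{1/3}\le2^{2l/3}\big(2\psi_u(2^{-l})\big)^{1/3}\le C\,2^{l/2}J_u(2^{-l})^{1/6}.
\]
Since $\psi_u(1/N)=(2J_u(1/N)/N)^{1/2}$, Young's inequality gives
\[
\cF_N(\tv_u)\le C\sum_{l\ge0:\,2^l\le N}(2^l/N)^{1/2}J_u(2^{-l})^{2/3}.
\]
By \eqref{eq:J}, the integrals $\int_s^tJ_u(q)^{2/3}\dd u$ are bounded, so it suffices to estimate their upper limit as $q\to0$. Cut $(s,t]$ into $2^k$ equal intervals $I$. By H\"older's inequality and \eqref{eq:J}, this upper limit is at most
\[
\sum_I|I|^{1/3}\mu(I)^{2/3}=\int_s^tf_k(u)^{2/3}\dd u,
\]
where $f_k=\mu(I)/|I|$ on $I$. The sequence $(f_k)$ is bounded in $L^1$ and converges to $J$ almost everywhere. Hence $(f_k^{2/3})$ is uniformly integrable, and we conclude by letting $k\to\infty$.
\end{proof}

\section{Growth of the gel}\label{sec:gel}

\subsection{Result}

For an interval $I$, let $3I$ be the concentric interval three times as long.

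\begin{prop}\label{prop:RH}
For any $A\ge1$, there is $\kappa_A>0$, depending only on $a$, $\Lambda$ and $A$, with the following property. If $3I\subset\R^+$ and $\mu(3I)\le A\mu(I)$, then
\[
\int_IJ_u^{2/3}\dd u\ge\kappa_A|I|^{1/3}\mu(I)^{2/3}.
\]
\end{prop}

The statement is invariant under rescaling. We thus assume that $I=[1,2]$, $\mu(I)=1$ and $\mu(0,3]\le A$, and we let the constants depend on $A$ until the end of the proof. Lemma~\ref{lem:upper} on $[t,t+q^\s]$ and Proposition~\ref{prop:holder} give, with $\eps=\beta\s$,
\begin{equation}\label{eq:small}
M_t(q)\le Cq^\eps,\qquad \psi_t(q)\le Cq^{1-a+\eps}\qquad(t\in[1,2],\ q\le1).
\end{equation}

\subsection{Coarse-grained model}

The rescaled solution lives on a very fine lattice, and it could be concentrated on a small part of it. Its entropy would then be too small to be useful. We get around this by giving each cluster of size $x$ a Poisson number of marks with mean $x$, and recording only this number. Precisely, with $\pi_m(x)=e^{-x}x^m/m!$, define for $m\ge1$
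\[
\tc_t(m)=\sum_x\pi_m(x)c_t(x),\qquad \tv_t(m)=\sum_x\pi_m(x)v_t(x).
\]
These are positive. Since $\pi_m(x+y)=\sum_{i=0}^m\pi_i(x)\pi_{m-i}(y)$, \eqref{eq:weak} yields
\begin{equation}\label{eq:coarse}
\dfdt\tc_t(m)=Q_m(\tv_t).
\end{equation}
Besides, $\sum_mm\,\tc_t(m)=n_t$, $\sum_m\tv_t(m)=\psi_t(1)$, and
\begin{equation}\label{eq:coarsepsi}
\sum_m\tv_t(m)(1-e^{-qm})=\psi_t(1-e^{-q})\le\psi_t(q).
\end{equation}
Let
\[
g_t(m)=r(m)\tc_t(m),\qquad \ell_t(m)=\frac{g_t(m)^{1/3}}{r(m)},\qquad\text{so that}\qquad \dfdt\ell_t(m)=\frac13g_t(m)^{-2/3}Q_m(\tv_t).
\]
The price of the coarse-graining is that $\tv$ differs from $g$. The difference is small at large sizes.

\begin{lemma}\label{lem:error}
There are constants $C$ and $\kappa$ such that, for $t\in[1,2]$ and $m\ge C$, with $\eta_m=\exp(-\kappa m^{1-a})$,
\begin{align}
g_t(m)^{1/3}H\big(\tv_t(m)/g_t(m)\big)&\le C\ell_t(m)+C\eta_m,\label{eq:err1}\\
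\big|\tv_t(m)^{1/3}-g_t(m)^{1/3}\big|&\le\tfrac12g_t(m)^{1/3}+C\eta_m.\label{eq:err2}
\end{align}
\end{lemma}

\begin{proof}
We drop the index $t$. Let $X$ take the value $x$ with probability $\pi_m(x)c(x)/\tc(m)$, and let $U=H(r(X)/r(m))$. By Jensen's inequality, $H(\tv(m)/g(m))\le\E(U)$. Let $\Gamma=\{x:|x-m|>m^{1-a/2}\}$.

When $X\notin\Gamma$, we have $U\le Cm^{-a}$ by \eqref{eq:r}, which accounts for the term $C\ell(m)$. In any case $U\le C(1+X)$, so that
\[
g(m)^{1/3}\E(U;X\in\Gamma)\le\big(g(m)\E(U^3;X\in\Gamma)\big)^{1/3}\le C\Big(m\sum_{x\in\Gamma}(1+x)^3\pi_m(x)c(x)\Big)^{1/3}.
\]
We have $\pi_m(x)\le\exp(-(\sqrt x-\sqrt m)^2)$ by Chernoff's bound, and $\pi_m(x)\le x^2/m!$ for $x\le1$. Hence $(1+x)^3\pi_m(x)\le C(x^2\wedge1)\exp(-\kappa m^{1-a})$ on $\Gamma$. As $\sum_x(x^2\wedge1)c(x)\le2M(1)\le C$, this proves \eqref{eq:err1}.

Finally, $|z-1|\le\frac14+(z-1)^2\le\frac14+H(z^3)$ for $z\ge0$, and $\ell(m)\le\Lambda m^{-a}g(m)^{1/3}$. So \eqref{eq:err1} implies \eqref{eq:err2} for large $m$.
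\end{proof}

\subsection{Proof of Proposition \ref{prop:RH}}

We show that a definite amount of entropy is carried to infinity during $[1,2]$, and then use Lemma~\ref{lem:loss}. All the times below are in $[1,2]$.

\begin{enumerate}
\item \emph{The weight.} Let
\[
G_t(m)=n_1-\sum_{i\ge1}i\,\tc_t(i)\Big(1-\frac{i-1}m\Big)_+,\qquad Z_t(m)=\sum_{i\le m}i\,\tv_t(i)\le Cm.
\]
The function $G_t$ is nonincreasing in $m$. By Jensen's inequality, $\sum_ii\pi_i(x)\big(\frac{i-1}m\wedge1\big)\le x\big(\frac xm\wedge1\big)$. Together with \eqref{eq:small}, this gives
\begin{equation}\label{eq:G}
0\le G_t(m)-\mu(1,t]\le2M_t(1/m)\le Cm^{-\eps}.
\end{equation}
Moreover, by \eqref{eq:coarse}, \eqref{eq:coarsepsi} and \eqref{eq:small},
\begin{equation}\label{eq:dG}
0\le\partial_tG_t(m)\le Z_t(m)\sum_j\tv_t(j)\Big(\frac jm\wedge1\Big)\le Cm^{a-1-\eps}Z_t(m).
\end{equation}
For a large parameter $B$, on which the constants will not depend, define
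\[
\chi_t(m)=\big(1-G_t(m)-Bm^{-\eps}\big)_+.
\]
This weight is nondecreasing in $m$, with values in $[0,1]$. It vanishes for $m\le m_0:=B^{1/\eps}$, and it vanishes identically at $t=2$.

\item \emph{Upper bound on the entropy.} Let $\cL(t)=\sum_m\theta_N(m)\chi_t(m)\ell_t(m)$, a Lipschitz function of $t$. If $\chi_t(i)>0$ and $j\le i$, then $\chi_t(i+j)-\chi_t(i)\ge\kappa Bj\,i^{-1-\eps}$. Computing $\Theta$ from $\tv_t$, we get from \eqref{eq:Theta} that
\[
\tv_t(i)^{1/3}\sum_j\big(\chi_t(i+j)-\chi_t(i)\big)\Theta_{ij}\ge\kappa B\,\tv_t(i)^{1/3}\,i^{-1-\eps}Z_t(i).
\]
On the other hand, by \eqref{eq:dG} and \eqref{eq:err2},
\[
\ell_t(i)\,\partial_t\chi_t(i)\ge-C\big(\tv_t(i)^{1/3}+\eta_i\big)i^{-1-\eps}Z_t(i).
\]
For large $B$, the sum of these two quantities is at least $-C\eta_i$. Where $\chi_t(i)=0$, we have $\partial_t\chi_t(i)=0$ for almost every $t$. Therefore \eqref{eq:cut} and \eqref{eq:err1} give, almost everywhere,
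\[
\cL'(t)\ge-C\cL(t)-C\eta-\cF_N(\tv_t),\qquad\text{where }\eta=\sum_{m>m_0}\eta_m.
\]
Since $\cL(2)=0$, Gronwall's lemma yields $\cL(t)\le C\eta+C\int_1^2\cF_N(\tv_u)\dd u$. We let $N\to\infty$ and use Lemma~\ref{lem:loss} to conclude that, for all $t$ and $m$,
\begin{equation}\label{eq:exit}
\chi_t(m)\ell_t(m)\le C\eta+C\int_1^2J_u^{2/3}\dd u.
\end{equation}

\item \emph{Lower bound on the entropy.} Choose $t_1$ with $\mu(1,t_1]=1/2$, and let
\[
m_1=\lceil(8B)^{1/\eps}\rceil,\qquad m_2=\lceil m_1^{2/(1-a)}\rceil.
\]
For large $B$, \eqref{eq:G} shows that $\chi_t(m)\ge1/4$ for $t\le t_1$ and $m\ge m_1$, and that $G_{t_1}(m_2)-G_1(m_2)\ge1/4$. By \eqref{eq:dG}, there is thus $t\le t_1$ with
\[
Z_t(m_2)\ge\kappa m_2^{1-a}\ge\kappa m_1^2\ge Z_t(m_1)+1.
\]
Hence $\tv_t(m)\ge m_2^{-2}$ for some $m\in(m_1,m_2]$.

Now, $m_2$ grows polynomially in $B$, whereas $\eta$ decays faster than any power of $B$. For large $B$, \eqref{eq:err2} then gives $\chi_t(m)\ell_t(m)\ge\kappa m_2^{-2}$, and the term $C\eta$ in \eqref{eq:exit} is less than half of this. Fixing such a $B$, we obtain $\int_1^2J_u^{2/3}\dd u\ge\kappa m_2^{-2}$. \qed
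\end{enumerate}

\subsection{Proof of Theorem \ref{th:gel}}

By H\"older's inequality, any interval as in Proposition~\ref{prop:RH} satisfies
\begin{equation}\label{eq:RH2}
\kappa_A^3\,|I|\,\mu(I)^2\le\big|I\cap\{J>0\}\big|\,\Big(\int_IJ_u\dd u\Big)^2.
\end{equation}

Assume that $\mu$ has a nonzero singular part. By the differentiation theorem for measures, there is $t>0$ such that $\mu(I)/|I|\to\infty$ and $\int_IJ=o(\mu(I))$, as the interval $I$ centered at $t$ shrinks. The first property implies that $\mu(3I)\le3\mu(I)$ for arbitrarily small $I$, and the second one then contradicts \eqref{eq:RH2}. Hence $\mu$ is absolutely continuous.

Assume now that $\{t>\Tgel:J_t=0\}$ has positive measure, and let $\rho=\kappa_{20}^3/5$. By Lebesgue's density theorem, there are $h_0>0$ and a set of positive measure of times $t>\Tgel$ such that
\[
\big|[t-h,t+h]\cap\{J>0\}\big|\le\rho h\qquad\text{for all }h\le h_0.
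\]
Pick two such times $s<t$, at distance $d\le h_0$. Cover $(s,t)$ by the intervals $s+d\,[2^{-k-1},2^{-k}]$ and $t-d\,[2^{-k-1},2^{-k}]$, $k\ge1$, and cut each of them into two halves. The resulting intervals $I$ satisfy $3I\subset(s,t)$, and each point belongs to at most $10$ of the intervals $3I$. Besides, $|I\cap\{J>0\}|\le4\rho|I|<\kappa_{20}^3|I|$, so \eqref{eq:RH2} forces $\mu(I)\le\mu(3I)/20$. Summing over $I$, we get $\mu(s,t)\le\mu(s,t)/2$. Thus $\mu(s,t)=0$, which contradicts Proposition~\ref{prop:nogap}. \qed

\section{Convergence}\label{sec:conv}

In this section, sizes are integers, and we fix a solution as in Theorem~\ref{th:main}. By \eqref{eq:Q}, $c_t(m)>0$ for all $t>0$ as soon as $m$ is a sum of sizes initially present. Hence there is $j_0$ such that $c_t(m)>0$ for all $m\ge j_0$ and $t>0$.

\subsection{Good times}

Let $D_{ij}(t)$ be the dissipation computed with $g=v=v_t$. For $k\ge j_0$, set $\cD_k(t)=\sum_{i,j\ge k}D_{ij}(t)$. By H\"older's inequality, and since $a>1/2$,
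\[
\sum_m\frac{v_t(m)^{1/3}}{r(m)}\le Cn_0^{1/3}\Big(\sum_mm^{-a-1/2}\Big)^{2/3}\le Cn_0^{1/3}.
\]
We apply \eqref{eq:cut} with $g=v=v_u$ and $\chi_m=\mathbf 1_{\{m\ge j_0\}}$, integrate in time, and let $N\to\infty$. By Lemma~\ref{lem:loss}, for $0<s<t$,
\[
\int_s^t\cD_{j_0}(u)\dd u\le Cn_0^{1/3}+C\int_s^tJ_u^{2/3}\dd u<\infty.
\]
Together with Theorem~\ref{th:gel}, this shows that almost every $t_0>\Tgel$ is \emph{good}, in the following sense:
\begin{itemize}
\item $(n_t)$ is differentiable at $t_0$, and $J:=J_{t_0}>0$;
\item $\cD_{j_0}(t_0)<\infty$, and $t_0$ is a Lebesgue point of $\cD_k$ for each integer $k\ge j_0$.
\end{itemize}
We fix a good time and prove \eqref{eq:main} there. From now on, constants may depend on the solution and on $t_0$.

Since $\cD_k(t_0)\to0$ as $k\to\infty$, and $\cD_{\sqrt N}\le\cD_k$ for large $N$, we have
\begin{equation}\label{eq:Dzero}
\lim_{N\to\infty}\int_0^1\cD_{\sqrt N}(t_0+sN^{-\s})\dd s=0.
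\end{equation}

\begin{lemma}\label{lem:good}
There are $C$ and $\kappa$ such that, for any $L$, if $q$ is small enough (depending on $L$) and $|t-t_0|\le Lq^\s$, then
\[
M_t(q)\le Cq^\s,\qquad \psi_t(q)\le Cq^{1/2},\qquad \psi_t'(q)\ge\kappa q^{-1/2}.
\]
\end{lemma}

\begin{proof}
We have $\mu(s,t]=J(t-s)+o(q^\s)$ uniformly for $s,t$ within $O(q^\s)$ of $t_0$. The first two bounds are then given by Lemma~\ref{lem:upper} on $[t,t+q^\s]$. Next, take $s=t-L'q^\s$, with a constant $L'$ so large that $\mu(s,t]-M_s(q)\ge q^\s$. Lemma~\ref{lem:wake} applies with $E\le CL'$, and gives $\psi_t'(q/2)\ge\kappa q^{\s-a}=\kappa q^{-1/2}$.
\end{proof}

\subsection{Tightness}

A large cluster absorbs many smaller ones, at all scales, and this smooths its distribution.

\begin{lemma}\label{lem:tight}
For any $L>0$, there is $C_L$ such that, for $N$ large enough, $|t-t_0|\le LN^{-\s}$ and $0\le d\le N/2$,
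\[
v_t(N)\le C_LN^{-3/2},\qquad |v_t(N)-v_t(N-d)|\le C_LN^{-3/2}(d/N)^{1/4}.
\]
\end{lemma}

\begin{proof}
In this proof, constants may depend on $L$, and $N$ is large.
\begin{enumerate}
\item \emph{Rates of absorption.} There is $d_0$ such that, whenever $|s-t_0|\le(L+2)N^{-\s}$,
\begin{equation}\label{eq:ellip}
\sum_jv_s(j)\Big(\frac jd\wedge1\Big)\le Cd^{-1/2}\ \ (1\le d\le N),\qquad \sum_{j\le d}j^2v_s(j)\ge\kappa d^{3/2}\ \ (d_0\le d\le N).
\end{equation}
The first bound follows from Lemma~\ref{lem:good} for large $d$, and is trivial for bounded $d$. For the second one, fix $A\ge1$ and $\eps\in(0,1)$. For large $d$, Lemma~\ref{lem:good} gives
\[
\kappa\sqrt{d/A}\le\psi_s'(A/d)\le C\sqrt{\eps d}+\sum_{\eps d<j\le d}jv_s(j)+Ce^{-A}\sqrt d,
\]
and it suffices to choose $A$ large, and then $\eps$ small. By continuity, we also have $v_s(j_0)\wedge v_s(j_0+1)\ge\kappa$.

\item \emph{Oscillation.} Let $\delta\in(0,1]$, and let $I=[t-\delta N^{-\s},t]$ be an interval of times as in Step~1. Let $S$ be the maximum of $v_s(k)$ for $s\in I$ and $N/4\le k\le N$. We claim that
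\begin{equation}\label{eq:osc}
|v_t(N)-v_t(N-d)|\le CS\delta^{-1}(d/N)^{1/4},\qquad 0\le d\le N/2.
\end{equation}
Write $\Delta_j(k)=v_s(k-j)-v_s(k)$. By \eqref{eq:Q} and \eqref{eq:ellip}, for $s\in I$ and $N/2\le k\le N$,
\begin{equation}\label{eq:linear}
\partial_sv_s(k)=r(k)\sum_{j<N/4}v_s(j)\Delta_j(k)+O(SN^\s).
\end{equation}
Let $\rho\le1/4$ and $B\ge1$ be parameters, and let $\omega(d)=(|d|/(\rho N))^{1/4}\wedge1$. For $s\in I$ and $N/4\le k,l\le N$, consider
\[
\Phi(s,k,l)=v_s(k)-v_s(l)-S\Big(B\omega(k-l)+2\,\frac{2N-k-l}N+\frac{(t-s)N^\s}\delta\Big).
\]
Assume that $\Phi$ has a positive maximum, attained at $(s,k,l)$. Then $k,l\ge N/2$ and $1\le d:=|k-l|<\rho N$. Moreover, $s$ is not the left end of $I$, so that $\partial_s\Phi\ge0$. By maximality, for $0\le i,j<N/4$,
\begin{equation}\label{eq:max}
\Delta_i(k)-\Delta_j(l)\le SB\big(\omega(k-l-i+j)-\omega(d)\big)+2S\,\frac{i+j}N.
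\end{equation}
We first deduce that
\begin{equation}\label{eq:gain}
\sum_{j<N/4}v_s(j)\big(\Delta_j(k)-\Delta_j(l)\big)\le-\kappa SB\omega(d)d^{-1/2}+CSN^{-1/2}.
\end{equation}
Indeed, $\omega(d+j)+\omega(d-j)-2\omega(d)\le-\kappa\omega(d)j^2/d^2$ for $j\le d$. If $d\ge d_0$, we add the inequalities \eqref{eq:max} for $(j,0)$ and $(0,j)$ when $j\le d$, use the pair $(j,j)$ when $j>d$, and conclude by \eqref{eq:ellip}. If $d<d_0$, we use the pairs $(j_0,j_0+1)$ and $(j_0+1,j_0)$, each with weight $v_s(j_0)\wedge v_s(j_0+1)$, and the pairs $(j,j)$ for the remaining weights.

To account for the factors $r(k)$ and $r(l)$ in \eqref{eq:linear}, write
\[
r(k)\Delta_j(k)-r(l)\Delta_j(l)=\big(r(k)\wedge r(l)\big)\big(\Delta_j(k)-\Delta_j(l)\big)+|r(k)-r(l)|\,\Delta_j^*,
\]
where $\Delta_j^*$ is $\Delta_j(k)$ or $-\Delta_j(l)$. We have $|r(k)-r(l)|\le C\rho N^a$ by \eqref{eq:r}. By \eqref{eq:max} and \eqref{eq:ellip}, summed over dyadic blocks,
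\begin{align*}
\sum_{j<N/4}v_s(j)\Delta_j^*&\le SB\omega(d)\sum_{j<N/4}v_s(j)\Big(\frac jd\wedge\Big(\frac jd\Big)^{1/4}\Big)+CSN^{-1/2}\\
&\le CSB\omega(d)d^{-1/2}+CSN^{-1/2}.
\end{align*}
We fix $\rho$ so small that the first term, multiplied by $|r(k)-r(l)|$, is absorbed by the gain from \eqref{eq:gain}. Since $\omega(d)d^{-1/2}\ge N^{-1/2}$, we arrive at
\[
\partial_s\Phi\le SN^\s(-\kappa B+C+\delta^{-1}),
\]
which is negative if $B$ is a large multiple of $\delta^{-1}$. Hence $\Phi\le0$ for this $B$. Evaluating at $(t,N,N-d)$ and $(t,N-d,N)$ proves \eqref{eq:osc}.

\item \emph{Uniform bound.} Fix a large $k_0$. For $k_1>k_0$, let $\Omega$ be the set of pairs $(k,s)$ with $k_0\le k\le k_1$ and $-L-2\le(s-t_0)k^\s\le L$. Set
\[
\delta(k,s)=1\wedge\big(L+2+(s-t_0)k^\s\big),
\]
and let $(N,t)$ maximize $\delta(k,s)^4k^{3/2}v_s(k)$ on $\Omega$. We show that the maximum is bounded independently of $k_1$.

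This is clear if $N<4k_0$. Otherwise, let $\delta=\delta(N,t)>0$. For $N/4\le k\le N$ and $t-\frac\delta2N^{-\s}\le s\le t$, the pair $(k,s)$ is in $\Omega$ and $\delta(k,s)\ge\delta/2$. Hence $v_s(k)\le128\,v_t(N)$ there. By \eqref{eq:osc}, $v_t(N-d)\ge v_t(N)/2$ for all integers $0\le d\le\kappa\delta^4N$. Summing over $d$ and using \eqref{eq:ellip}, we get $\delta^4Nv_t(N)\le CN^{-1/2}$, as required.

Therefore $v_s(k)\le Ck^{-3/2}$ whenever $k\ge k_0$ and $-L-1\le(s-t_0)k^\s\le L$. This gives the first bound of the lemma, and \eqref{eq:osc} with $\delta=1$ gives the second one. \qedhere
\end{enumerate}
\end{proof}

\subsection{Identification of the limit}

For $s\in[0,1]$, write $t=t_0+sN^{-\s}$ and define
\[
w^N_s(x)=N^{3/2}v_t(\lceil Nx\rceil),\qquad \psi^N_s(q)=N^{1/2}\psi_t(q/N),\qquad M^N_s(q)=N^\s M_t(q/N).
\]
We have to prove that $w_0^N(1)\to\sqrt{J/2\pi}$.

By Lemma~\ref{lem:tight}, for each $s$, the sequence $(w_s^N)$ is relatively compact for locally uniform convergence on $(0,\infty)$, and its limit points are continuous. By \eqref{eq:r}, the same holds for $N^{-a}r(Nx)$. In view of \eqref{eq:Dzero}, it is thus enough to work along a subsequence such that
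\begin{equation}\label{eq:subseq}
w_0^N\to w_0,\qquad N^{-a}r(Nx)\to r_\infty(x),\qquad \cD_{\sqrt N}(t_0+sN^{-\s})\to0\ \text{ for almost every }s.
\end{equation}

By Lemma~\ref{lem:good}, for any fixed $x>0$ and $N$ large enough,
\[
\sum_{k\le Nx}kv_t(k)\le C(Nx)^{1/2},\qquad \sum_{k\ge Nx}v_t(k)\le C(Nx)^{-1/2},\qquad \sum_{k\ge Nx}kc_t(k)\le C(Nx)^{-\s},
\]
with $C$ independent of $x$. So no mass is lost at $0$ or $\infty$ in the transforms. Precisely, if $w_s^N\to w$ along a further subsequence, then
\begin{equation}\label{eq:limits}
\psi_s^N(q)\to\psi(q):=\int_0^\infty(1-e^{-qx})w(x)\dd x,\qquad M_s^N(q)\to\int_0^\infty(1-e^{-qx})\frac{x\,w(x)}{r_\infty(x)}\dd x.
\end{equation}
Similarly, $(\psi_s^N)'\to\psi'$, and $N^{1/2}\sum_{k\ge Nx}v_t(k)\to V(x):=\int_x^\infty w$ locally uniformly. Finally, $\psi'(q)\ge\kappa q^{-1/2}$ for all $q$. This implies that $V(0+)=\psi(\infty)=\infty$. It also implies that $\psi'(0+)=\infty$, so that $w$ has unbounded support and $V>0$.

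\begin{lemma}\label{lem:rigid}
For almost every $s\in[0,1]$, any limit point $w$ of $(w_s^N)$ is of the form $hx^{-3/2}$.
\end{lemma}

\begin{proof}
Take $s$ as in \eqref{eq:subseq}. Since $H(z)\ge2(z^{1/3}-1)^2$,
\[
D_{ij}\ge2v_{i+j}^{-1/3}\int_{V_{j+1}}^{V_j}\xi^{1/2}\big(\xi^{1/2}v_i^{1/3}-v_{i+j}^{1/3}\big)^2\dd y.
\]
We sum this over $i/N$ and $j/N$ in a compact subset of $(0,\infty)$. There, $v_{i+j}\le CN^{-3/2}$, and $\xi$ is bounded below. Passing to the limit in the Riemann sums, we obtain by continuity that
\[
w(y)\Big(\xi\big(V(x),V(y)\big)^{1/2}w(x)^{1/3}-w(x+y)^{1/3}\Big)^2=0\qquad\text{for all }x,y>0.
\]
If $w(x)$ and $w(y)$ are both positive, we may use this twice, and get
\[
\frac{w(x)V(y)^3}{(V(x)^2+V(y)^2)^{3/2}}=w(x+y)=\frac{w(y)V(x)^3}{(V(x)^2+V(y)^2)^{3/2}}.
\]
The continuous function $w/V^3$ thus takes exactly one nonzero value, so it is constant. But $w/V^3=\frac12(V^{-2})'$, and $V(0+)=\infty$. Hence $V^{-2}$ is linear, which is the result.
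\end{proof}

Let us finish the proof of Theorem~\ref{th:main}. For $w(x)=hx^{-3/2}$, we have $\psi(q)=2h\sqrt{\pi q}$, so that $\psi\psi'=2\pi h^2$. By Lemma~\ref{lem:rigid}, for almost every $s$ and all $q$,
\[
\psi_s^N(q)(\psi_s^N)'(q)-2\pi w_s^N(1)^2\to0.
\]
These quantities are bounded uniformly in $s$, by Lemmas~\ref{lem:good} and \ref{lem:tight}. Since $N^\s\mu(t_0,t_0+sN^{-\s}]\to Js$, the identity \eqref{eq:flux} gives, for all $s\in[0,1]$ and $q>0$,
\begin{equation}\label{eq:final}
2\pi\int_0^sw_u^N(1)^2\dd u=Js+M_s^N(q)-M_0^N(q)+o(1).
\end{equation}
The left-hand side does not depend on $q$, and $\limsup_N|M_s^N(q)-M_0^N(q)|\le Cq^\s$. Letting $q\to0$, we see that the left-hand side converges to $Js$.

Going back to \eqref{eq:final}, it follows that $M_s^N(q)-M_0^N(q)\to0$ for every $q$. By \eqref{eq:limits} and the injectivity of the Laplace transform, the only limit point of $(w_s^N)$ is $w_0$, for every $s$. By Lemma~\ref{lem:rigid}, $w_0(x)=hx^{-3/2}$, and \eqref{eq:final} shows that $2\pi h^2=J$. Thus $N^{3/2}v_{t_0}(N)\to\sqrt{J/2\pi}$, which is \eqref{eq:main}. The estimate on the tail of the mass follows by summation. \qed

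\section{Conclusion}\label{sec:conclusion}

\subsection{Back to particle systems}

Start with $N$ monomers, and let two clusters of sizes $m$ and $m'$ merge at rate $r(m)r(m')/N$. This is the Marcus--Lushnikov process. Since $r(m)=o(m)$, its concentration process is tight as $N\to\infty$, and any limit point is almost surely a solution of \eqref{eq:smolu}, see \cite{Jeon,Norris}. In contrast with the multiplicative case of \cite{FL,MN}, no threshold is needed to make the gel inert, because large clusters carry a negligible share of the total reactivity.

Theorems~\ref{th:gel} and \ref{th:main} thus apply almost surely to any limit point. This plain coagulation process, in which nothing is frozen or burnt, exhibits SOC.

\subsection{Exceptional times}

Propositions~\ref{prop:holder} and \ref{prop:nogap} hold at all times, but we prove \eqref{eq:main} only at almost every time. We expect that $J$ is continuous and positive on $(\Tgel,\infty)$, and that \eqref{eq:main} holds throughout this interval. Our argument does not give this, because a finite total dissipation could concentrate around a null set of times. For the same reason, it says nothing about the tail at $\Tgel$ itself.

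\subsection{Assumption on the kernel}

The condition $a>1/2$ is what produces gelation, and it is also what bounds the entropy $\cL_t$ in terms of the mass. The condition $a<1$ ensures that the flux across a size is due to clusters of comparable size.

The product form is used in a more essential way. It is the reason why the derivative of $\cL_t$ involves only the operator $Q$, so that a single inequality covers all reactivities. For the kernels $m^a(m')^b+m^b(m')^a$ with $0<a<b<1<a+b$, the predicted exponent is $(3+a+b)/2$. We do not know an analogue of Proposition~\ref{prop:mono} in that case.

\end{document}
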